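\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ac}{\mathcal A}
\newcommand{\vk}{\varkappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Critical operators and the Navier--Stokes attractor]{Critical Birman--Schwinger operators and the dimension of the two-dimensional Navier--Stokes attractor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact surface we consider the Navier--Stokes equations in vorticity form, with the free boundary condition if there is a boundary, and with a force of Grashof number $G$. We prove that the fractal dimension of the global attractor is at most $CG^{2/3}$. This removes the logarithmic factor from the 1988 estimate of Constantin, Foias and Temam, and on the torus it matches the lower bound of Liu. We also show that the order $G^{2/3}$ is attained on every compact surface. The upper bound comes from a trace estimate for a Birman--Schwinger operator of critical order, which involves only the total mass of the measure $|\nabla\omega|^2dx$.
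\end{abstract}
\maketitle

\section{Introduction}

\subsection{Critical operators associated with measures}
Rozenblum \cite{R}, continuing his work with Shargorodsky \cite{RS}, studied operators $T_P=A^*PA$. Here $P$ is a possibly singular measure in a domain of $\R^N$, and $A$ has the critical order $-N/2$. If $P$ has an $L\log L$ density with respect to an Ahlfors regular measure, then the eigenvalues of $T_P$ are $O(1/j)$, whatever the dimension of the support. On a rectifiable set, the coefficient of the logarithmic divergence of the trace, that is, the Dixmier--Connes integral, is proportional to the mass of $P$. Separated parts of $P$ contribute additively.

We study an operator of the same form, whose weighted traces are also controlled by the mass of the measure. It arises in a problem of hydrodynamics. In dimension two the Biot--Savart operator has the critical order $-1$, and the equations of motion control exactly the mass of the measure which accompanies it.

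\subsection{The attractor and its dimension}
Let $M$ be a compact connected oriented Riemannian surface of area $|M|$, possibly with smooth boundary. We consider the equation
\begin{equation}\label{NS}
\partial_t\omega+K\omega\cdot\nabla\omega=\nu\Delta\omega+\curl f,\qquad K=\nabla^\perp\Delta^{-1}.
\end{equation}
Here $\nu>0$, and $f$ is a square integrable vector field independent of time. If $M$ is closed, $\omega$ has mean zero. Otherwise $\Delta$ carries the Dirichlet condition.

Equation \eqref{NS} is equivalent to the Navier--Stokes system for the velocity $u=K\omega$ in three classical settings:
\begin{itemize}
\item a flat torus, with velocity and force of mean zero;
\item a sphere with any metric, the viscous term being given by the Hodge Laplacian;
\item a simply connected plane domain with the free boundary condition $u\cdot n=0$, $\curl u=0$.
\end{itemize}
On other surfaces it is the system with the harmonic part of the velocity suppressed.

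The equation has a global attractor $\Ac$. We write $\dim_H\Ac\le\dim_F\Ac$ for its Hausdorff and fractal (upper box-counting) dimensions in the $L^2$ norm of the vorticity. They are to be estimated in terms of the Grashof number
\[
G=\nu^{-2}|M|\,\|f\|,
\]
where $\|\cdot\|$ always denotes the $L^2$ norm.

\subsection{Earlier estimates}
For the torus, Constantin, Foias and Temam \cite{CFT} proved that
\begin{equation}\label{CFT}
\dim_F\Ac\le C\,G^{2/3}\bigl(1+\log(1+G)\bigr)^{1/3}.
\end{equation}
Doering and Gibbon \cite{DG} simplified the proof. Ilyin \cite{I1,I2} extended the estimate to the sphere and to the free boundary condition. In the other direction, Liu \cite{Liu} used Kolmogorov flows to find forces on the torus with $\dim_H\Ac\ge cG^{2/3}$.

This left the question whether the logarithm in \eqref{CFT} is needed. It has a physical side. Kraichnan's theory \cite{Kr} suggests that the number of degrees of freedom is of order $|M|\vk_\eta^2$, where
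\begin{equation}\label{eta}
\vk_\eta=\Bigl(\frac{\eta}{\nu^3}\Bigr)^{1/6},\qquad
\eta=\frac{\nu}{|M|}\limsup_{t\to\infty}\sup_{\omega(0)\in\Ac}\frac1t\int_0^t\|\nabla\omega(s)\|^2ds .
\end{equation}
The estimate of \cite{CFT} confirms this up to a logarithm, and that logarithm has been linked to logarithmic corrections of the energy spectrum \cite{Oh}. To our knowledge \eqref{CFT} has remained the best upper bound; see the survey \cite{Z}.

\subsection{Main results}
We prove that the logarithm is not needed. For every $M$ there is a scale invariant constant $\theta(M)$ such that, for all $\nu$ and $f$,
\begin{equation}\label{main1}
\dim_F\Ac\le 4.17\,\theta(M)\,|M|\vk_\eta^2\le 4.17\,\theta(M)\,G^{2/3}.
\end{equation}
This is Theorem \ref{T.dim}. It gives
\[
\dim_F\Ac\le0.22\,G^{2/3}\ \text{ on the square torus},\qquad
\dim_F\Ac\le0.25\,G^{2/3}\ \text{ on the round sphere}.
\]
For convex domains the constant is absolute. These cases are treated in Section \ref{S.ex}.

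In Section \ref{S.low} we show that the order is attained on every surface. Let $D_M(G)$ be the supremum of $\dim_F\Ac$ over all forces with Grashof number at most $G$. There are \emph{absolute} constants $c,C>0$ such that
\begin{equation}\label{main2}
c\,G^{2/3}\le D_M(G)\le C\,G^{2/3}\qquad\text{for all }G\ge G_0(M).
\end{equation}
The same holds for the Hausdorff dimension. We do not claim that the constants are optimal. Our results do not cover the no-slip boundary condition, for which the measure $|\nabla\omega|^2dx$ is not controlled in the way we need.

\subsection{Alternative approaches}
The only term of the linearized equation that can expand volumes is $R\zeta=K\zeta\cdot\nabla\omega$. The operator $R^*R$ is a critical Birman--Schwinger operator for the measure $P=|\nabla\omega|^2dx$. The estimates of \cite{Sol,R} would give $s_j(R)=O(j^{-1/2})$, and hence the order $G^{2/3}$, if the density of $P$ were suitably bounded in $L\log L$. But the enstrophy balance bounds only its $L^1$ norm, and that does not even bound $\|R\|$. The proofs of \eqref{CFT} use instead the supremum of $\sum_i|K\zeta_i|^2$ for orthonormal $\zeta_i$, and this quantity really can be logarithmically large.

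We estimate neither $s_j(R)$ nor this supremum. We use the trace of $T_P$ against a function of the Laplacian, which is bounded by the mass of $P$ for every measure. The viscosity then supplies the decay at high frequencies. Hilbert--Schmidt bounds on frequency bands are also the basis of the modulated operators of \cite{KLPS}, and our use of occupation numbers follows Li and Yau \cite{LY}.

The lower bound uses many separated copies of an unstable vortex of Vishik \cite{V}. This construction is due to Kostianko, Ilyin, Stone and Zelik \cite{KISZ}, who applied it in plane domains. We carry it over to curved surfaces by a compactness argument, a non-self-adjoint counterpart of the additivity used in \cite{R,RS}.

\section{Boundedness}\label{S.bd}

\subsection{The semigroup}
Let $H=L^2(M)$ and $V=H^1_0(M)$ if $\partial M\ne\varnothing$. If $M$ is closed, let $H$ and $V$ consist of the functions of mean zero in $L^2(M)$ and $H^1(M)$. We interpret $\curl f$ as the functional $\zeta\mapsto-(f,\nabla^\perp\zeta)$ on $V$.

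We recall the standard theory of \eqref{NS}; see \cite{BV,T,I1}. The field $K\zeta$ is divergence free and tangent to $\partial M$, and
\begin{equation}\label{Kbd}
\|K\zeta\|_{L^4}\le C\|\zeta\|,\qquad \|K\zeta\|_{L^\infty}\le C\|\nabla\zeta\|.
\end{equation}
The equation defines a semigroup $S_t$ on $H$, and testing it with $\omega$ gives
\begin{equation}\label{enst}
\frac{d}{dt}\|\omega\|^2+\nu\|\nabla\omega\|^2\le\nu^{-1}\|f\|^2 .
\end{equation}
For $w=\omega+\nu^{-1}\Delta^{-1}\curl f$, the second bound in \eqref{Kbd} gives $\frac{d}{dt}\|\nabla w\|^2\le C\nu^{-1}\|\nabla\omega\|^4$. By \eqref{enst} and the uniform Gronwall lemma, there is an absorbing ball in $V$. Hence there is a global attractor $\Ac$, compact in $H$. It also follows from \eqref{enst} that $\eta\le\|f\|^2/(\nu|M|)$, that is,
\begin{equation}\label{kG}
|M|\vk_\eta^2\le G^{2/3}.
\end{equation}

By \eqref{Kbd}, the nonlinear term is a continuous quadratic map from $L^2(0,t;V)\cap H^1(0,t;V')$ to $L^2(0,t;V')$. The implicit function theorem shows that $S_t$ is smooth on $H$. Its differential is the solution operator of $\partial_t\zeta=L(\omega)\zeta$, where
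\[
L(\omega)\zeta=\nu\Delta\zeta-K\omega\cdot\nabla\zeta-K\zeta\cdot\nabla\omega .
\]
Put
\[
q(n)=\limsup_{t\to\infty}\sup_{\omega(0)\in\Ac}\frac1t\int_0^t\sup_{\zeta_1,\dots,\zeta_n}\sum_{i=1}^n\langle L(\omega(s))\zeta_i,\zeta_i\rangle\,ds,
\]
where $\zeta_1,\dots,\zeta_n\in V$ are orthonormal in $H$. We use two known results.

\begin{thm}[Chepyzhov and Ilyin \cite{CI}; see also \cite{CFT,T}]\label{T.CI}
If $q(n)\le b-an$ for all $n\ge1$, with $a,b>0$, then $\dim_F\Ac\le b/a$.
\end{thm}

\begin{thm}[Babin and Vishik \cite{BV}]\label{T.BV}
Let $\Omega$ be a stationary solution. If $L(\Omega)$ has $N$ eigenvalues with positive real part, counted with algebraic multiplicity, then $\Ac$ contains a $C^1$ manifold of dimension $N$.
\end{thm}

\subsection{The spectral function of the velocity}
Let $e_j$ be an orthonormal basis of $H$ with $-\Delta e_j=\lambda_je_j$ and $0<\lambda_1\le\lambda_2\le\cdots$. The fields $v_j=\lambda_j^{-1/2}\nabla^\perp e_j$ are orthonormal, and $Ke_j=-\lambda_j^{-1/2}v_j$. For a unit tangent vector $\xi$ at $x$, put
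\[
E(\lambda;x,\xi)=\sum_{\lambda_j\le\lambda}(v_j(x)\cdot\xi)^2,\qquad
\theta(M)=\sup_{\lambda,x,\xi}\frac{E(\lambda;x,\xi)}{\lambda}.
\]
The number $\theta(M)$ does not change when the metric is multiplied by a constant.

\begin{lem}\label{L.E}
There is an absolute constant $\theta_*$ such that, on every $M$, we have $E(\lambda;x,\xi)\le\theta_*\lambda$ for all $x$, $\xi$ and all $\lambda$ above some threshold $\lambda_M$. In particular, $\theta(M)<\infty$.
\end{lem}

\begin{proof}
The quantity $E(\lambda;x,\xi)$ is the maximum of $(\nabla^\perp\psi(x)\cdot\xi)^2$ over all $\psi\in\operatorname{span}\{e_j:\lambda_j\le\lambda\}$ with $\|\nabla\psi\|=1$. Rescale the metric so that $\lambda$ becomes $1$. Then $\|\Delta\psi\|\le1$ and $\|\nabla\Delta\psi\|\le1$.

If the original $\lambda$ is large, $x$ lies in the inner half of a chart of fixed size, in which the metric is $C^3$-close to the Euclidean one. The chart is a disc, or a half-disc with its flat side on $\partial M$. The local $H^3$ estimate and the embedding $H^3\subset C^1$ bound $|\nabla\psi(x)|$ by an absolute multiple of $\|\Delta\psi\|_{H^1}+\|\psi-c\|_{H^1}$, with norms taken over the chart. Here $c$ is the mean of $\psi$ for a disc, and $c=0$ for a half-disc. By Poincar\'e's inequality both norms are bounded by an absolute constant.

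Finally, $E$ is nondecreasing in $\lambda$ and vanishes for $\lambda<\lambda_1$. So $\theta(M)$ is finite.
\end{proof}

Consequently, the inequality
\begin{equation}\label{Eb}
E(\lambda;x,\xi)\le\theta\lambda+\theta_0\qquad\text{for all }\lambda>0,\ x,\ \xi
\end{equation}
holds both with $(\theta,\theta_0)=(\theta(M),0)$ and with $(\theta,\theta_0)=(\theta_*,\theta_*\lambda_M)$.

\section{Trace and dimension estimates}\label{S.tr}

Let $P$ be a finite positive Borel measure on $M$, and let $\xi$ be a Borel field of unit vectors. We associate with them the Birman--Schwinger form
\[
t_P[\zeta]=\int_M(\xi\cdot K\zeta)^2\,dP,
\]
defined for smooth $\zeta\in H$. It need not be bounded in $H$. Its weighted traces, however, are controlled by the mass of $P$.

\begin{prop}\label{P.mass}
Assume \eqref{Eb}. Let $\phi\ge0$ be continuous, nonincreasing and integrable on $(0,\infty)$, and put $I(\phi)=\theta\int_0^\infty\phi\,d\lambda+\theta_0\phi(\lambda_1)$. Then
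\begin{equation}\label{mass}
\sum_j\phi(\lambda_j)\lambda_j\,t_P[e_j]\le I(\phi)P(M),\qquad
\sum_j\phi(\lambda_j)\le2|M|\,I(\phi).
\end{equation}
\end{prop}

\begin{proof}
Write $\phi(\lambda_j)=\int_{\lambda_j}^\infty(-d\phi)$. By \eqref{Eb} and integration by parts,
\[
\sum_j\phi(\lambda_j)(v_j(x)\cdot\xi)^2=\int_{\lambda_1}^\infty E(\lambda;x,\xi)\,(-d\phi(\lambda))\le I(\phi).
\]
Since $\lambda_jt_P[e_j]=\int(v_j\cdot\xi)^2dP$, integration against $P$ gives the first inequality. For the second, add the pointwise bounds for two orthogonal directions and integrate over $M$.
\end{proof}

In particular, each band $\lambda<\lambda_j\le2\lambda$ contributes at most $2\theta(M)P(M)$ to $\sum_jt_P[e_j]$. This bound replaces the $L\log L$ eigenvalue estimate in our argument.

\begin{thm}\label{T.trace}
Assume \eqref{Eb}, and put $\theta_1=\theta_0\lambda_1^{-1/2}$ and $c_0=2+\frac17\log8$. Let $\vk>0$ and $\omega\in V$, and let $\zeta_1,\dots,\zeta_n\in V$ be orthonormal in $H$. Then
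\begin{equation}\label{trace}
\sum_{i=1}^n\langle L(\omega)\zeta_i,\zeta_i\rangle\le-\frac74\nu\vk^2n+\nu|M|\bigl(5\theta\vk^4+6\theta_1\vk^3\bigr)+\frac{\|\nabla\omega\|^2}{\nu}\Bigl(\frac{c_0\theta}{\vk^2}+\frac{\theta_1}{\vk^3}\Bigr).
\end{equation}
\end{thm}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the span of the $\zeta_i$, and put $n_j=\|\Pi e_j\|^2$. Then
\[
0\le n_j\le1,\qquad\sum_jn_j=n,\qquad\sum_j\lambda_jn_j=\sum_i\|\nabla\zeta_i\|^2 .
\]
The transport term does not contribute, since $(K\omega\cdot\nabla\zeta_i,\zeta_i)=0$.

Let $R\zeta=K\zeta\cdot\nabla\omega$. By \eqref{Kbd} and $V\subset L^4$, the functional $\zeta\mapsto(R\zeta,\zeta_i)$ is continuous on $H$. We may therefore expand its argument in the basis $e_j$:
\[
\sum_i(R\zeta_i,\zeta_i)=\sum_j\sum_i(\zeta_i,e_j)(Re_j,\zeta_i)=\sum_j(Re_j,\Pi e_j).
\]
Take $P=|\nabla\omega|^2dx$, and take $\xi=\nabla\omega/|\nabla\omega|$ where $\nabla\omega\neq0$. Then $\|Re_j\|^2=t_P[e_j]$. For any positive function $w$,
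\[
|(Re_j,\Pi e_j)|\le\sqrt{n_j\,t_P[e_j]}\le\nu w(\lambda_j)n_j+\frac{t_P[e_j]}{4\nu w(\lambda_j)}.
\]
Hence
\begin{equation}\label{split}
\sum_i\langle L(\omega)\zeta_i,\zeta_i\rangle\le\nu\sum_j\bigl(w(\lambda_j)-\lambda_j\bigr)n_j+\frac1{4\nu}\sum_j\frac{t_P[e_j]}{w(\lambda_j)} .
\end{equation}

The weight must make the last sum converge at both ends of the spectrum. With $\Lambda=2\vk^2$, we choose
\[
w(\lambda)=\begin{cases}\frac18\Lambda^{3/2}\lambda^{-1/2},&\lambda\le\Lambda,\\[2pt] \lambda-\frac78\Lambda,&\lambda\ge\Lambda,\end{cases}
\]
and put
\[
\phi_1(\lambda)=w(\lambda)-\lambda+\tfrac78\Lambda,\qquad\phi_2(\lambda)=\frac1{\lambda w(\lambda)} .
\]
Both functions are continuous, nonnegative and nonincreasing, and $\phi_1$ vanishes for $\lambda\ge\Lambda$. Direct computation gives
\begin{gather*}
\int_0^\infty\phi_1\,d\lambda=\tfrac58\Lambda^2,\qquad
\int_0^\infty\phi_2\,d\lambda=\bigl(16+\tfrac87\log8\bigr)\Lambda^{-1},\\
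\phi_1(\lambda)\le\Lambda^{3/2}\lambda^{-1/2},\qquad\phi_2(\lambda)\le8\Lambda^{-3/2}\lambda^{-1/2}.
\end{gather*}
Since $0\le n_j\le1$, the first sum in \eqref{split} is at most $\sum_j\phi_1(\lambda_j)-\frac78\Lambda n$. By Proposition \ref{P.mass}, the right-hand side of \eqref{split} is therefore at most
\[
-\tfrac78\nu\Lambda n+2\nu|M|\,I(\phi_1)+\frac{\|\nabla\omega\|^2}{4\nu}I(\phi_2).
\]
Substituting $\Lambda=2\vk^2$ gives \eqref{trace}.
\end{proof}

\begin{thm}\label{T.dim}
The estimate \eqref{main1} holds for all $\nu$ and $f$. Moreover,
\begin{equation}\label{univ}
\dim_F\Ac\le4.17\,\theta_*G^{2/3}+C_MG^{1/3},
\end{equation}
where $\theta_*$ is the absolute constant of Lemma \ref{L.E} and $C_M$ depends only on $M$.
\end{thm}

\begin{proof}
Let $\vk>\vk_\eta$. By \eqref{eta}, the long time average of $\|\nabla\omega\|^2$ on $\Ac$ is at most $\nu^2|M|\vk^6$. The bound \eqref{trace} is affine in $\|\nabla\omega\|^2$, so averaging it gives
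\begin{equation}\label{qn}
q(n)\le\nu\vk^2\Bigl(-\tfrac74n+(5+c_0)\theta|M|\vk^2+7\theta_1|M|\vk\Bigr).
\end{equation}
We have $\frac47(5+c_0)=4+\frac4{49}\log8<4.17$. Apply Theorem \ref{T.CI} and let $\vk\downarrow\vk_\eta$. The result is
\[
\dim_F\Ac\le4.17\,\theta|M|\vk_\eta^2+4\theta_1|M|\vk_\eta .
\]
It remains to use \eqref{kG} and the two choices of $(\theta,\theta_0)$ in \eqref{Eb}.
\end{proof}

The upper bound in \eqref{main2} follows from \eqref{univ}.

\section{Examples, applications}\label{S.ex}

\subsection{The square torus}
By scale invariance we may take $M=(\R/2\pi\Z)^2$. Each eigenspace is invariant under translations and under rotation through a right angle. So $E$ does not depend on $x$ or $\xi$, and
\[
E=\frac{N(\lambda)}{8\pi^2},\qquad N(\lambda)=\#\{k\in\Z^2:0<|k|^2\le\lambda\}.
\]
We have $N(\lambda)\le4\lambda$. For $\lambda\ge29$ this follows from $N(\lambda)+1\le\pi(\sqrt\lambda+2^{-1/2})^2$, and for $\lambda<29$ it is a direct count. Equality holds at $\lambda=1$, so $\theta(M)=1/(2\pi^2)$.

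\begin{cor}\label{C.torus}
On a square torus, $\dim_F\Ac\le0.22\,|M|\vk_\eta^2\le0.22\,G^{2/3}$.
\end{cor}

\subsection{The round sphere}
On the unit sphere the eigenvalue $l(l+1)$ has multiplicity $2l+1$. By rotation invariance,
\[
E=\frac{l(l+2)}{8\pi}\qquad\text{for }l(l+1)\le\lambda<(l+1)(l+2).
\]
The ratio $E/\lambda$ is largest at $\lambda=2$, so $\theta(M)=3/(16\pi)$.

\begin{cor}
On a round sphere, $\dim_F\Ac\le0.25\,|M|\vk_\eta^2\le0.25\,G^{2/3}$.
\end{cor}

\subsection{Convex domains}
Here the estimate does not depend on the shape, however elongated.

\begin{cor}
There is an absolute constant $C$ such that $\dim_F\Ac\le CG^{2/3}$ for every smooth bounded convex domain in $\R^2$, with the free boundary condition.
\end{cor}

\begin{proof}
We bound $\theta(M)$. Comparison with the heat kernel of the plane at time $1/\lambda$ gives $\sum_{\lambda_j\le\lambda}e_j(x)^2\le e\lambda/(4\pi)\le\lambda$. Let $\psi\in\operatorname{span}\{e_j:\lambda_j\le\lambda\}$ with $\|\psi\|=1$, and put $r=\lambda^{-1/2}$. Then $|\psi|\le r^{-1}$ and $|\Delta\psi|\le r^{-3}$.

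Let $y$ be the distance to a supporting line of $M$. By the maximum principle, $|\psi|\le r^{-3}(2ry-y^2/2)$ in $M\cap\{y<r\}$. Hence $|\psi(x)|\le2r^{-2}d(x)$ everywhere, where $d$ is the distance to $\partial M$.

On the disc of radius $s=\min(d(x),r)$ about $x$, we thus have $|\psi|\le4r^{-2}s$. The interior gradient estimate gives
\[
|\nabla\psi(x)|\le C(r^{-2}+sr^{-3})\le2C\lambda .
\]
By duality, $\sum_{\lambda_j\le\lambda}(\nabla^\perp e_j(x)\cdot\xi)^2\le C'\lambda^2$. Summing over the bands $2^{-m-1}\lambda<\lambda_j\le2^{-m}\lambda$, $m\ge0$, we obtain $E\le4C'\lambda$.
\end{proof}

\subsection{The large volume limit}
Consider square tori of growing area, and forces with $|M|^{-1}\|f\|^2\le F^2$. Corollary \ref{C.torus} and \eqref{qn} give
\[
\frac{\dim_F\Ac}{|M|}\le0.22\,F^{2/3}\nu^{-4/3},\qquad
\frac{\sup_nq(n)}{|M|}\le0.37\,F^{4/3}\nu^{-5/3}.
\]
The second quantity bounds the sum of the positive Lyapunov exponents per unit area. Both densities are therefore bounded independently of the size of the torus, whereas the bound given by \eqref{CFT} diverges.

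\section{Lower estimates}\label{S.low}

\begin{thm}\label{T.low}
There is an absolute constant $c>0$ with the following property. For every $M$ and every $G\ge G_0(M)$, there is a smooth force with Grashof number at most $G$ for which $\dim_H\Ac\ge cG^{2/3}$.
\end{thm}

Rescaling $t$ and $\omega$, we assume that $\nu=1$. Multiplying the metric by a constant and rescaling time preserves the stream function, the Grashof number and the dimension. We may therefore work on the dilated surface $M_\ve$, whose metric is $\ve^{-2}$ times that of $M$.

In this section functions are complex valued. For an open set $B$, put
\[
\tn\psi_B^2=\int_B\bigl(|\nabla\psi|^2+|\Delta\psi|^2\bigr).
\]
We omit $B$ when it is the whole surface. Let $W$ be the Hilbert space of functions with finite norm. They are required to vanish on the boundary if there is one, and are taken modulo constants otherwise. On the plane, $C_c^\infty$ is dense in $W$.

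For a real, smooth, compactly supported function $\Psi$, put $U=\nabla^\perp\Psi$, $\Omega=\Delta\Psi$, and
\begin{equation}\label{tau}
\tau_z(\psi,\varphi)=\int\Bigl(z\nabla\psi\cdot\nabla\bar\varphi+\Delta\psi\,\Delta\bar\varphi+(U\Delta\psi+\Omega\nabla^\perp\psi)\cdot\nabla\bar\varphi\Bigr).
\end{equation}
This is the weak form of $(z-L(\Omega))\Delta\psi$, tested against $-\bar\varphi$. We regard $\tau_z$ as an operator from $W$ to its antidual, whose norm is denoted by $\|\cdot\|_*$. The norm $\|\cdot\|_{*,B}$ is defined by using only test functions in $C_c^\infty(B)$.

For $\re z>0$, the first two terms of \eqref{tau} are coercive. The third is compact, by Rellich's theorem applied to $\nabla\varphi$ on $\supp\Psi$. So $\tau_z$ is Fredholm of index zero. It is coercive for large real $z$, and hence invertible outside a discrete subset of the right half-plane.

\subsection{One vortex in the plane}
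Let $L^2_m$ be the space of functions in $L^2(\R^2)$ invariant under rotation through $2\pi/m$, where $m\ge2$. For $\zeta\in L_m^2$, the field $K\zeta$ is the unique divergence free field with curl $\zeta$ which is equivariant under this rotation and has square integrable gradient. We need the following theorem of Vishik \cite{V}, in the compactly supported form proved in \cite[Section 2]{ABC}.

\begin{thm}\label{T.V}
There are $m\ge2$, a radial $\Psi\in C_c^\infty(\R^2)$, a number $z_*$ with $\re z_*>0$, and a nonzero $\zeta_*\in L^2_m$ such that $z_*\zeta_*+U\cdot\nabla\zeta_*+K\zeta_*\cdot\nabla\Omega=0$.
\end{thm}

The passage to positive viscosity is known; see \cite{KISZ}. We include the argument.

\begin{lem}\label{L.one}
There are $\Psi\in C_c^\infty(\R^2)$ and a circle $\Gamma\subset\{\re z>0\}$ with centre $z_0$ such that, on the plane, $\tau_{z_0}$ has a nontrivial kernel and $\tau_z$ is injective for all $z\in\Gamma$.
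\end{lem}

\begin{proof}
Start with the vortex of Theorem \ref{T.V}. The operator $R\zeta=K\zeta\cdot\nabla\Omega$ is compact on $L^2_m$, because $K\zeta$ has mean zero on centred discs and $\|\nabla K\zeta\|=\|\zeta\|$.

For $\sigma\ge0$, the operators $A_\sigma=\sigma\Delta-U\cdot\nabla$ are maximal dissipative on $L_m^2$. They converge to $A_0$ on its core $C_c^\infty\cap L^2_m$ as $\sigma\to0$, so their resolvents converge strongly. Therefore $F_\sigma(z)=1+(z-A_\sigma)^{-1}R$ converges to $F_0(z)$ in norm, locally uniformly in $\re z>0$.

By the analytic Fredholm theorem, $F_0$ is invertible on a small circle about $z_*$. Suppose that $F_\sigma$ were invertible in the whole enclosed disc, along a sequence $\sigma\to0$. The maximum principle would then bound $F_\sigma(z_*)^{-1}$ uniformly, which contradicts $F_0(z_*)\zeta_*=0$. So for small $\sigma>0$ there is a point $z$ of the disc at which $F_\sigma(z)$ has a nontrivial kernel.

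Replace $\Psi$ by $\Psi/\sigma$ and put $z_0=z/\sigma$. We obtain $\zeta\ne0$ with
\[
(z_0-\Delta)\zeta=-\dv X,\qquad X=U\zeta+\Omega K\zeta\in L^2 .
\]
The Fourier transform shows that $\zeta=\Delta\psi$ with $\psi\in W$, and $\nabla^\perp\psi=K\zeta$ by equivariance. Thus $\tau_{z_0}\psi=0$. Since the exceptional values of $z$ are discrete, a suitable $\Gamma$ exists.
\end{proof}

We fix $\Psi$ and $\Gamma$, and choose $r\ge1$ with $\supp\Psi\subset B(r)=\{|y|<r\}$. If the metric is $\rho|dy|^2$, then \eqref{tau} is obtained from the Euclidean expression by inserting the factor $\rho^{-1}$ in its second and third terms.

\begin{lem}\label{L.loc}
For every $\delta>0$ there is $r_1\ge2r$ with the following property. If $B(r_1)$ carries a metric $\rho|dy|^2$ with $|\rho-1|\le1/r_1$, then for all $z\in\Gamma$ and all $\psi$ with $\tn\psi_{B(r_1)}<\infty$,
\[
\|\nabla\psi\|_{L^2(B(r))}\le\delta\tn\psi_{B(r_1)}+r_1\|\tau_z\psi\|_{*,B(r_1)} .
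\]
\end{lem}

\begin{proof}
Otherwise, for all large integers $n$ there are $\rho_n$ with $|\rho_n-1|\le1/n$, points $z_n\in\Gamma$, and functions $\psi_n$ such that
\[
\|\nabla\psi_n\|_{L^2(B(r))}=1,\qquad\tn{\psi_n}_{B(n)}\le\delta^{-1},\qquad\|\tau_{z_n}\psi_n\|_{*,B(n)}\le n^{-1}.
\]
Subtract constants and use interior $H^2$ estimates. Along a subsequence, $z_n\to z\in\Gamma$, and $\psi_n\to\psi$ weakly in $H^2_{\rm loc}$ and strongly in $H^1_{\rm loc}$. The limit is a nonzero element of $W(\R^2)$, and it satisfies the Euclidean equation $\tau_z\psi=0$. This contradicts Lemma \ref{L.one}.
\end{proof}

\subsection{Many vortices on a surface}
\begin{proof}[Proof of Theorem \ref{T.low}]
Suppose that the interior of $M_\ve$ contains disjoint isothermal discs $B_1(r_2),\dots,B_N(r_2)$, with metrics $\rho_i|dy|^2$ and $\|\rho_i-1\|_{C^1}\le\beta\le\frac12$. The numbers $r_2\ge2r$ and $\beta$ will be chosen independently of $M$. Put a copy of $\Psi$ in each disc. From now on, on $M_\ve$, the symbols $U$, $\Omega$ and $\tau_z$ refer to the sum of these copies. The constants $C,C_1,C_2,\dots$ below are absolute.

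\emph{Step 1: a bound on $\Gamma$.}
Let $S=\bigcup_iB_i(r)$. The third term of $\tau_z(\psi,\psi)$ is at most $C\tn\psi\,\|\nabla\psi\|_{L^2(S)}$ in modulus. Taking real parts, we find for $z\in\Gamma$ that
\begin{equation}\label{gard}
\tn\psi\le C_1\bigl(\|\tau_z\psi\|_*+\|\nabla\psi\|_{L^2(S)}\bigr).
\end{equation}
Take $r_1$ from Lemma \ref{L.loc} with $\delta=1/(2C_1)$, and require $r_2\ge r_1$ and $\beta\le1/r_1$. Functions supported in different discs are orthogonal in $W$, so
\[
\sum_i\|\tau_z\psi\|_{*,B_i(r_1)}^2\le\|\tau_z\psi\|_*^2 .
\]
Summing the local estimates in $\ell^2$ gives $\|\nabla\psi\|_{L^2(S)}\le\delta\tn\psi+r_1\|\tau_z\psi\|_*$. Together with \eqref{gard}, this yields
\begin{equation}\label{res}
\tn\psi\le C_2\|\tau_z\psi\|_*\qquad(z\in\Gamma),\qquad C_2=2C_1(1+r_1).
\end{equation}
In particular, $\tau_z$ is invertible on $\Gamma$. The constant $C_2$ does not depend on $r_2$, $\beta$ or $N$.

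\emph{Step 2: approximate eigenfunctions.}
By Lemma \ref{L.one} and density, there is $\psi_0\in C_c^\infty(\R^2)$ with $\tn{\psi_0}=1$ and $\|\tau_{z_0}\psi_0\|_*\le\beta$ on the plane. Choose $r_2\ge r_1$ so that $\supp\psi_0\subset B(r_2/2)$, and let $\psi_i$ be the copy of $\psi_0$ in the $i$th disc.

Let $\varphi\in W(M_\ve)$. In the $i$th disc, subtract the mean of $\varphi$ and multiply by a cutoff $\chi(y/r_2)$ equal to $1$ on $B(r_2/2)$. This does not change $\tau_{z_0}(\psi_i,\varphi)$. By Poincar\'e's inequality, the resulting function on the plane has norm at most $C\tn\varphi_{B_i(r_2)}$. The curved and Euclidean forms differ by $O(\beta)$ in norm. Hence
\[
|\tau_{z_0}(\psi_i,\varphi)|\le C\beta\tn\varphi_{B_i(r_2)} .
\]
The $\psi_i$ are orthogonal and have norms comparable to $1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{quasi}
\|\tau_{z_0}\psi\|_*\le C_3\beta\tn\psi\qquad\text{for }\psi\in Y=\operatorname{span}\{\psi_1,\dots,\psi_N\}.
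\end{equation}
The constant $C_3$ does not depend on $\beta$ or $r_2$. We now fix $\beta\le1/r_1$ with $C_2C_3\beta\le\frac12$. This also fixes $\psi_0$ and $r_2$.

\emph{Step 3: counting eigenvalues.}
Write $\tau_z=\tau_{z_0}+(z-z_0)J$, where $J$ is given by the Dirichlet integral. Then $\tau_z^{-1}J=\Delta^{-1}(z-L(\Omega))^{-1}\Delta$. So the operator
\[
Q=\frac1{2\pi i}\oint_\Gamma\tau_z^{-1}J\,dz
\]
is similar to the Riesz projection of $L(\Omega)$ for the eigenvalues inside $\Gamma$. For $\psi\in Y$,
\[
Q\psi-\psi=-\frac1{2\pi i}\oint_\Gamma\frac{\tau_z^{-1}\tau_{z_0}\psi}{z-z_0}\,dz .
\]
By \eqref{res} and \eqref{quasi}, $\tn{Q\psi-\psi}\le\frac12\tn\psi$. Thus $Q$ is injective on $Y$, and $L(\Omega)$ has at least $N$ eigenvalues with positive real part.

\emph{Step 4: the force.}
For small $\ve$, discs with the required properties exist in $M_\ve$, with $N\ge c_1|M_\ve|$ and $c_1>0$ absolute. Indeed, centre them at a maximal $4r_2$-separated set of points at distance at least $2r_2$ from the boundary. Use a finite isothermal atlas of $M$, rescaled so that $\rho_i(0)=1$. Then $\rho_i\to1$ in $C^1$, uniformly in $i$, as $\ve\to0$. Clearly $N\le|M_\ve|$ as well.

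The function $\Omega$ is a stationary solution of \eqref{NS} for the force
\[
f=K\dv(\Omega U-\nabla\Omega),\qquad\|f\|\le\|\Omega U-\nabla\Omega\|\le C_4\sqrt N .
\]
Its Grashof number is therefore at most $C_4|M_\ve|^{3/2}$. Given a large $G$, choose $\ve$ so that $C_4|M_\ve|^{3/2}=G$. By Step 3 and Theorem \ref{T.BV},
\[
\dim_H\Ac\ge N\ge c_1C_4^{-2/3}G^{2/3}.\qedhere
\]
\end{proof}

Theorems \ref{T.dim} and \ref{T.low} together prove \eqref{main2}.

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. \textbf{196} (2022), 415--455.

\bibitem{BV} A. V. Babin, M. I. Vishik, \emph{Attractors of evolution equations}, North-Holland, 1992.

\bibitem{CI} V. V. Chepyzhov, A. A. Ilyin, \emph{On the fractal dimension of invariant sets; applications to Navier--Stokes equations}, Discrete Contin. Dyn. Syst. \textbf{10} (2004), 117--135.

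\bibitem{CFT} P. Constantin, C. Foias, R. Temam, \emph{On the dimension of the attractors in two-dimensional turbulence}, Physica D \textbf{30} (1988), 284--296.

\bibitem{DG} C. R. Doering, J. D. Gibbon, \emph{Note on the Constantin--Foias--Temam attractor dimension estimate for two-dimensional turbulence}, Physica D \textbf{48} (1991), 471--480.

\bibitem{I1} A. A. Ilyin, \emph{Partially dissipative semigroups generated by the Navier--Stokes system on two-dimensional manifolds, and their attractors}, Mat. Sb. \textbf{184} (1993), no. 1, 55--88.

\bibitem{I2} A. A. Ilyin, \emph{Navier--Stokes equations on the rotating sphere. A simple proof of the attractor dimension estimate}, Nonlinearity \textbf{7} (1994), 31--39.

\bibitem{KLPS} N. Kalton, S. Lord, D. Potapov, F. Sukochev, \emph{Traces of compact operators and the noncommutative residue}, Adv. Math. \textbf{235} (2013), 1--55.

\bibitem{KISZ} A. Kostianko, A. Ilyin, D. Stone, S. Zelik, \emph{Multi-vortices and lower bounds for the attractor dimension of 2D Navier--Stokes equations}, Dokl. Math. \textbf{109} (2024).

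\bibitem{Kr} R. H. Kraichnan, \emph{Inertial ranges in two-dimensional turbulence}, Phys. Fluids \textbf{10} (1967), 1417--1423.

\bibitem{LY} P. Li, S.-T. Yau, \emph{On the Schr\"odinger equation and the eigenvalue problem}, Comm. Math. Phys. \textbf{88} (1983), 309--318.

\bibitem{Liu} V. X. Liu, \emph{A sharp lower bound for the Hausdorff dimension of the global attractors of the 2D Navier--Stokes equations}, Comm. Math. Phys. \textbf{158} (1993), 327--339.

\bibitem{Oh} K. Ohkitani, \emph{Log-corrected energy spectrum and dimension of attractor in two-dimensional turbulence}, Phys. Fluids A \textbf{1} (1989), 451--452.

\bibitem{R} G. Rozenblum, \emph{Eigenvalues of singular measures and Connes' noncommutative integration}, J. Spectr. Theory \textbf{12} (2022), 259--300.

\bibitem{RS} G. Rozenblum, E. Shargorodsky, \emph{Eigenvalue estimates and asymptotics for weighted pseudodifferential operators with singular measures in the critical case}, in: Partial Differential Equations, Spectral Theory, and Mathematical Physics, EMS Press, 2021.

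\bibitem{Sol} M. Solomyak, \emph{Piecewise-polynomial approximation of functions from $H^\ell((0,1)^d)$, $2\ell=d$, and applications to the spectral theory of the Schr\"odinger operator}, Israel J. Math. \textbf{86} (1994), 253--275.

\bibitem{T} R. Temam, \emph{Infinite-dimensional dynamical systems in mechanics and physics}, 2nd ed., Springer, 1997.

\bibitem{V} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid}, Parts I and II, arXiv:1805.09426 and arXiv:1805.09440.

\bibitem{Z} S. Zelik, \emph{Attractors. Then and now}, Russian Math. Surveys \textbf{78} (2023), 635--777.

\end{thebibliography}

\end{document}
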